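\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\TR}{TR}
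\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Torsion and the homotopy invariance of rho-invariants\\
for arbitrary discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a countable discrete group. Every bounded trace $\tau$ on
the maximal $C^*$-algebra of $\Gamma$ defines an eta invariant $\eta_\tau$
of the signature operator of a closed odd-dimensional manifold over
$B\Gamma$. Special cases are
\begin{itemize}
\item the rho-invariants of Atiyah, Patodi and Singer,
\item the Cheeger--Gromov invariant,
\item Lott's delocalized eta invariants for finite conjugacy classes.
\end{itemize}
Piazza and Schick proved that these are homotopy invariants if $\Gamma$ is
torsion-free and the appropriate Baum--Connes map is bijective. We drop both
hypotheses and determine, up to rational multiples, all the ways in which
homotopy invariance can fail. For two homotopy equivalent manifolds there is
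a rational combination $a$ of projections in the group algebras of finite
cyclic subgroups such that their invariants $\eta_\tau$ differ by $\tau(a)$,
simultaneously for all $\tau$ with $\tau(1)=0$. Rationally, the differences
span all functionals of this form.

It follows that $\eta_\tau$ is a homotopy invariant \emph{if and only if}
$\tau$ vanishes on the elements of finite order, and that the
Cheeger--Gromov invariant modulo $\QQ$ is a homotopy invariant for every
group. The torsion-free case contains the conjectures of Mathai and
Weinberger. The proof combines a bordism argument with a transfer to a
finite-dimensional space of paths.
\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{sec:intro}

Let $\Gamma$ be a countable discrete group and $C^*\Gamma$ its maximal
$C^*$-algebra. We study pairs $(M,u)$ consisting of a closed oriented
Riemannian manifold of odd dimension and a map $u\colon M\to B\Gamma$. Two
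pairs are \emph{oriented $\Gamma$-homotopy equivalent} if
$u'\simeq u\circ f$ for an orientation preserving homotopy equivalence
$f\colon M'\to M$. By a \emph{trace} we mean a bounded linear functional
which vanishes on commutators; it need not be positive. Our conventions for
the signature operator are those of \cite{PS}.

\subsection{Eta invariants associated to traces}

Let $\cD$ be the signature operator of $M$ twisted by the flat bundle
$u^*E\Gamma\times_\Gamma C^*\Gamma$. Integration over the diagonal assigns
to a smoothing operator its trace $\TR$, which lies in
$C^*\Gamma/\overline{[C^*\Gamma,C^*\Gamma]}$.

\begin{definition}
For a trace $\tau$ on $C^*\Gamma$ put
\[
\eta_\tau(M,u):=\frac1{\sqrt\pi}\int_0^\infty
\tau\bigl(\TR(\cD e^{-t\cD^2})\bigr)\,\frac{dt}{\sqrt t}.
\]
\end{definition}

For positive $\tau$ the integral converges by \cite[Section 8]{PS}, applied
to the von Neumann algebra of the GNS representation. Every trace is a
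linear combination of positive ones, so $\eta_\tau$ is always defined. It is
linear in $\tau$. By \cite[Appendix C]{PS}, a homomorphism
$j\colon\Gamma\to G$ and a trace $\sigma$ on $C^*G$ satisfy
\begin{equation}\label{eq:natural}
\eta_\sigma(M,Bj\circ u)=\eta_{\sigma\circ j}(M,u).
\end{equation}
Write $\tau_e$ for the canonical trace. The three classical invariants arise
from traces with $\tau(1)=0$, see \cite[Section 8]{PS}.
\begin{itemize}
\item If $\lambda_1,\lambda_2\colon\Gamma\to U(d)$ are representations, then
$\tr\lambda_1-\tr\lambda_2$ gives the Atiyah--Patodi--Singer invariant
$\rho_{\lambda_1-\lambda_2}$.
\item The difference of $\tau_e$ and the trivial character gives the
Cheeger--Gromov invariant $\rho_{(2)}$.
\item The indicator function of a finite conjugacy class
$\langle g\rangle\neq\{e\}$ gives Lott's invariant $\eta_{\langle g\rangle}$.
\end{itemize}

\subsection{Statement of the results}

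Let $\cT(\Gamma)\subset\CC\Gamma$ be the rational span of the projections in
the algebras $\CC H$, where $H$ runs through the finite cyclic subgroups of
$\Gamma$.

\begin{theorem}\label{theo:main}
Let $\Gamma$ be any countable discrete group.
\begin{enumerate}
\item If $(M,u)$ and $(M',u')$ are oriented $\Gamma$-homotopy equivalent,
there is an element $a\in\cT(\Gamma)$ such that
\[
\eta_\tau(M',u')-\eta_\tau(M,u)=\tau(a)
\]
for every trace $\tau$ on $C^*\Gamma$ with $\tau(1)=0$.
\item Conversely, for each $a\in\cT(\Gamma)$ the functional
$\tau\mapsto\tau(a)$ on these traces is a rational linear combination of
such differences, with manifolds of dimensions $5$ and $7$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:iff}
The invariant $\eta_\tau$ is an oriented $\Gamma$-homotopy invariant in all
odd dimensions if and only if $\tau(g)=0$ for every $g\in\Gamma$ of finite
order, including $g=e$.
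\end{corollary}

\begin{corollary}\label{cor:three}
Let $(M,u)$ and $(M',u')$ be oriented $\Gamma$-homotopy equivalent.
\begin{enumerate}
\item Their invariants $\rho_{\lambda_1-\lambda_2}$ agree if $\lambda_1$ and
$\lambda_2$ are isomorphic on each finite cyclic subgroup.
\item Their invariants $\rho_{(2)}$ differ by a rational number.
\item Their invariants $\eta_{\langle g\rangle}$, for a finite conjugacy
class, agree if $g$ has infinite order. They differ by an element of
$\QQ(e^{2\pi i/d})$ if $g$ has order $d>1$.
\item If $\Gamma$ is torsion-free, all three invariants agree.
\end{enumerate}
\end{corollary}

\begin{remark}
For $\rho_{\lambda_1-\lambda_2}$ and $\rho_{(2)}$, part (4) was conjectured
by Weinberger and Mathai \cite{We,Ma}; see also \cite[Conjecture A]{KL} and
\cite[Section 1.8.4]{LR}. Keswani \cite{Ke1,Ke2} proved it when the maximal
Baum--Connes map is bijective. Piazza and Schick \cite{PS} gave another
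proof, which covers general traces under the same hypothesis, and covers
$\eta_{\langle g\rangle}$ under the reduced Baum--Connes conjecture. Later
proofs use the analytic surgery sequence \cite{HR2,BR}. Weinberger \cite{We}
and Chang \cite{Ch} assumed instead the $L$-theory isomorphism conjecture,
which holds for instance for hyperbolic and CAT(0) groups \cite{BL}. The
maximal Baum--Connes hypothesis fails for infinite groups with property (T).
According to the recent preprint \cite{OA2}, the reduced one also fails for
a torsion-free group.

For groups with torsion, Weinberger showed that
$\rho_{\lambda_1-\lambda_2}$ is a homotopy invariant modulo $\QQ$ (appendix
to \cite{FL}). Chang and Weinberger \cite{CW} showed that torsion destroys
the homotopy invariance of $\rho_{(2)}$. Part (2) of Theorem
\ref{theo:main} is classical surgery theory of the same kind, and the new
content is in part (1). The results of \cite{PS} on positive scalar
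curvature are not addressed here.
\end{remark}

The following theorem replaces the surjectivity of the Baum--Connes map. If
$h\in M_n(\CC G)$ is self-adjoint and invertible in $M_n(\CC G)$, its
\emph{signature class} is
\[
\sgn(h):=[1_{(0,\infty)}(h)]-[1_{(-\infty,0)}(h)]\in K_0(C^*G).
\]

\begin{theorem}\label{theo:assembly}
For every countable group $G$, every signature class lies in the image of
the assembly map $\mu_{max}\colon K_0^G(\underline EG)\to K_0(C^*G)$.
\end{theorem}

\subsection{General principle of the proof}

\begin{enumerate}
\item For a large parameter $T$ we construct a compact contractible manifold
$X$, whose points approximate paths of length about $T$. A given finite
subset of $G$ acts on $X$ up to homotopy. The maps and the homotopies act on
$L^2$-forms with norms \emph{bounded independently of $T$}.
\item We construct an almost equivariant map from $X$ to a neighbourhood of
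the unit sphere of $\ell^2G$. Its derivative has \emph{trace norm}
$O(1/\sqrt{\log T})$.
\item We transfer $h$ to $X\times X$. By (1) this gives an operator with a
uniform spectral gap. By (2) the operator almost commutes with an invertible
Clifford multiplication. This produces a $K$-homology cycle on a proper
$G$-space with index $\sgn(h)$, and proves Theorem \ref{theo:assembly}.
\item In \cite{PS}, injectivity of the Baum--Connes map provides a bordism.
We use instead a bordism over a power of $\Gamma$, which always exists.
\end{enumerate}

Several ideas are borrowed. Transfers to spaces of paths go back to Farrell
and Jones \cite{FJ}. Homotopy actions, and the symmetric structure on the
tensor product of a complex with its dual, are used as in Bartels--L\"uck
\cite{BL}. The map in (2) is modelled on the spherical maps of Besson,
Courtois and Gallot \cite{BCG}. Step (2) is also close in spirit to OpenAI's
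proof of the $\ell^1$-Bass conjecture \cite{OA1}, which uses averages along
paths, exponentially weighted centres, Fisher information bounds and
averaging over scales. No result of that preprint is needed. In (3) we use
the operators $D\pm S$ of Higson and Roe \cite{HR1}, a discrete version of
the weighted Bott--Dirac operator of Higson and Kasparov \cite{HK}, and a
truncation like that of the spectral localizer \cite{LSB}.

\subsection{Plan of the paper}

{\bf Section \ref{sec:index}} states the index theory that we use. Steps
(1), (2) and (3) occupy {\bf Sections \ref{sec:paths}, \ref{sec:map}} and
{\bf \ref{sec:assembly}}. {\bf Section \ref{sec:bordism}} contains step (4)
and the proofs of Theorem \ref{theo:main} and its corollaries.
{\bf Appendix \ref{sec:app}} derives the signature formula in the generality
needed.

\section{Index theory: statement of results}\label{sec:index}

\subsection{Signatures of manifolds with boundary}

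Let $W$ be a compact oriented Riemannian manifold of dimension $2k$, of
product type near the boundary, with a map to $BG$. A positive trace
$\sigma$ on $C^*G$ generates a finite von Neumann algebra $\mathcal N$. Let
$\sgn_\sigma(W)$ be the von Neumann signature of the intersection form of
$W$ with coefficients in $\mathcal N$. If $k$ is odd, the form is made
Hermitian by the power of $i$ which occurs in the signature grading.

\begin{theorem}\label{theo:aps}
$\sgn_\sigma(W)=\sigma(1)\int_WL(W)-\frac12\eta_\sigma(\partial W)$, where
$L(W)$ is the Hirzebruch form.
\end{theorem}

For even $k$ this is stated in \cite[Section 14]{PS}, following
\cite{Va,LS}. Appendix \ref{sec:app} gives an argument for all $k$.

\begin{proposition}\label{prop:glue}
Let $W$ and $W'$ be two such manifolds whose boundaries are oriented
$G$-homotopy equivalent. There is an invertible self-adjoint matrix $h$ over
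$\CC G$ such that
\[
\eta_\sigma(\partial W')-\eta_\sigma(\partial W)=2\sigma(\sgn h)
\]
for all traces $\sigma$ with $\sigma(1)=0$.
\end{proposition}

\begin{proof}
Gluing along the homotopy equivalence gives a finite Poincar\'e complex
$W''=W\cup-W'$ over $BG$. Since $2$ is invertible in $\CC G$, algebraic
surgery makes its symmetric Poincar\'e complex over $\CC G$ cobordant to a
nonsingular $(-1)^k$-Hermitian form on a finitely generated free module
\cite{Ra}. Let $h$ be the matrix of this form, made Hermitian as above.

Let $\sigma$ be positive, and take coefficients in the ring of operators
affiliated to $\mathcal N$. This ring is von Neumann regular, so finitely
generated projective modules are closed under kernels and cokernels. As over
a field, a nonsingular Hermitian form has the same signature as its
restriction to the orthogonal of a finitely generated isotropic submodule.
The usual proof of cobordism invariance therefore gives
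$\sgn_\sigma(W'')=\sigma(\sgn h)$.

The image of $H_k(\partial W)$ in $H_k(W'')$ is isotropic. By duality and
Mayer--Vietoris its orthogonal is the image of $H_k(W)\oplus H_k(W')$. This
gives Novikov additivity,
$\sgn_\sigma(W'')=\sgn_\sigma(W)-\sgn_\sigma(W')$. By Theorem \ref{theo:aps},
\[
\sigma(\sgn h)=\sigma(1)\Bigl(\int_WL(W)-\int_{W'}L(W')\Bigr)
-\tfrac12\eta_\sigma(\partial W)+\tfrac12\eta_\sigma(\partial W').
\]
Both sides are linear in $\sigma$, so the identity holds for all traces.
\end{proof}

\subsection{Traces on the image of the assembly map}

We need two known facts.
\begin{itemize}
\item[(A)] If $\pi$ is a group and $x\in K_0(B\pi)$, the index class
$\mathrm{Ind}(x)\in K_0(C^*\pi)$ satisfies
$\sigma(\mathrm{Ind}\,x)=m\,\sigma(1)$ for all traces $\sigma$, with an
integer $m$ depending only on $x$ \cite[Theorem 3.1 and Section 4.1]{PS}.
\item[(B)] The image of $\mu_{max}\otimes\QQ$ in degree zero is spanned by
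the classes $m_*(\mathrm{Ind}(x)\otimes[p])$. Here $H\subset G$ is a finite
cyclic subgroup with centralizer $Z_GH$, $x\in K_0(BZ_GH)$, $p\in\CC H$ is a
projection, and $m\colon Z_GH\times H\to G$ is the multiplication.
\end{itemize}
Fact (B) is the surjectivity of L\"uck's equivariant Chern character
\cite{Lu}, combined with the compatibility of $\mu_{max}$ with products and
with group homomorphisms \cite{MV}.

\begin{proposition}\label{prop:traces}
If $y$ is in the image of $\mu_{max}$, there is $a\in\cT(G)$ with
$\sigma(y)=\sigma(a)$ for all traces $\sigma$ on $C^*G$.
\end{proposition}

\begin{proof}
It suffices to treat the classes in (B). Since $p$ commutes with $Z_GH$, the
functional $b\mapsto\sigma(bp)$ is a trace on $C^*(Z_GH)$. By (A) its value
on $\mathrm{Ind}(x)$ is a fixed integer times $\sigma(p)$.
\end{proof}

\section{A finite-dimensional space of paths}\label{sec:paths}

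\subsection{Geometric set-up}

Let $G$ be generated by a finite symmetric set $\Sigma\ni e$, with word
length $|\cdot|$. Let $T$ be a large integer. \emph{The letter $C$ denotes
constants, varying from line to line, which do not depend on $T$.}

Consider the $2$-complex with one vertex, a loop for each element of
$\Sigma^2$, and a triangle for each relation $s\cdot s'=ss'$ with
$s,s'\in\Sigma$. Embed it in $\RR^5$ with the vertex at the origin, and let
$\Omega$ be an open regular neighbourhood. It has a pointed $G$-covering
$\tilde\Omega$. Represent the loops by smooth maps
$\alpha_s\colon\RR\to\Omega$ supported in $[0,1]$, with $\alpha_e=0$. For
$s,s'\in\Sigma$ fix a smooth homotopy from $\alpha_s+\alpha_{s'}(\cdot-1)$
to $\alpha_{ss'}$ through maps $\RR\to\Omega$ supported in $[0,2]$.

Choose a compact set $K\subset\Omega$ and a number $\ell$ such that all
these maps belong to
\[
\cW:=\{w\colon\RR\to K\mid w\text{ is $\ell$-Lipschitz, }
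w(t)=0\text{ for }t\le0\}.
\]
Choose $\delta>0$ such that the closed $2\delta$-neighbourhood $K'$ of $K$
lies in $\Omega$. A \emph{move} is a pair $(\alpha,a)$ with $a\ge0$ and
$\alpha\in\cW$ supported in $[0,a]$. It acts on $\cW$ by
$w\mapsto\alpha+w(\cdot-a)$.

\subsection{Approximation by trigonometric polynomials}

Given $b>4$ and $\Lambda>0$, let $V$ be the space of functions
$x(t)=e^{t/T}p(t)$, where $p\colon\RR\to\RR^5$ is a trigonometric polynomial
of period $bT$ with frequencies in $[-\Lambda,\Lambda]$. We use the norms
\[
|x|_0^2=\int_0^{bT}|p(t)|^2\,dt,\qquad \|x\|=\sup_t|p(t)|.
\]
The shift $L_ax=x(\cdot-a)$ preserves $V$, and $e^{a/T}L_a$ is an isometry
for both norms. The shift is generated by the linear vector field
$\xi(x)=-x'$. By Parseval's identity and Bernstein's inequality, $\xi$ has
operator norm at most $\Lambda+1$ for both norms.

Fix a real Schwartz function $k$ with integral $1$ whose Fourier transform
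is supported in $[-1,1]$, and put $k_\Lambda(t)=\Lambda k(\Lambda t)$. For a
bounded function $w$ vanishing on the negative axis define
\[
\bar w(t)=\sum_{j\in\ZZ}e^{-t/T-jb}\,w(t+jbT),\qquad
\cE w(t)=e^{t/T}(k_\Lambda*\bar w)(t).
\]
The map $\cE$ is linear, takes values in $V$ and commutes with shifts.

\begin{lemma}\label{lem:encode}
The numbers $b$ and $\Lambda$ can be chosen independently of $T$ so that
$|\cE w(t)-w(t)|\le\delta$ for $w\in\cW$ and $t\in[0,4T]$. Then
$\dim V\le CT$ and $\|\cE w\|\le C$ for $w\in\cW$. Moreover
$|\cE\alpha|_0\le C\sup|\alpha|$ for every $\alpha$ supported in $[0,2]$.
\end{lemma}

\begin{proof}
For $w\in\cW$ the function $\bar w$ is bounded and Lipschitz, with constants
independent of $T$, $b$ and $\Lambda$. Hence
$k_\Lambda*\bar w-\bar w=O(1/\Lambda)$ uniformly. For $t\in[0,4T]$ the terms
of $\bar w(t)$ with $j<0$ vanish, and those with $j>0$ add up to
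$O(e^{-b})$. Since $e^{t/T}\le e^4$, it suffices to take $b$ and $\Lambda$
large. The remaining bounds follow by counting frequencies and from Young's
inequality.
\end{proof}

We fix such $b$ and $\Lambda$. A move $(\alpha,a)$ acts on $V$ by the affine
map $F(x)=\cE\alpha+L_ax$, and $\cE$ intertwines the two actions.

\begin{lemma}\label{lem:X}
There is a compact contractible domain $X\subset V$ with smooth boundary
which every move maps into itself, and such that for each $x\in X$ there is
$w\in\cW$ with $\|x-\cE w\|\le e^{-4}\delta$.
\end{lemma}

\begin{proof}
Put $r=e^{-4}\delta/4$ and $\phi(x)=\inf_{w\in\cW}\|x-\cE w\|$. This
function is proper and $1$-Lipschitz, and $\phi(Fx)\le e^{-a/T}\phi(x)$ for
every move. Let $m$ be a smooth probability measure on $V$ which is radial
for $|\cdot|_0$ and supported in $\{\|v\|\le r\}$. Put
$\bar\phi(x)=\int\phi(x+v)\,dm(v)$. As $m$ is invariant under $e^{a/T}L_a$,
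\[
\bar\phi(Fx)=\int\phi(Fx+e^{a/T}L_av)\,dm(v)
\le e^{-a/T}\bar\phi(x)+(1-e^{-a/T})r .
\]
Take a regular value $r'\in(2r,3r)$ and let $X=\{\bar\phi\le r'\}$. This
domain is preserved by the moves, and
$\{\phi\le r\}\subset X\subset\{\phi<4r\}$. The maps $L_a$, $a\ge0$, deform
$X$ within itself into the convex subset $\{\|x\|\le r\}$. So $X$ is
contractible.
\end{proof}

\subsection{The action on $L^2$-forms}

The Euclidean length of $\xi$ on $X$ can be of order $\sqrt T$. We therefore
give $X$ the Riemannian metric which on covectors is
$|\theta|^2=|\theta|_0^2+|\theta(\xi)|^2$. For forms $\omega$ and tangent
vectors $v$ we then have
\begin{equation}\label{eq:metric}
|\omega|^2=|\omega|_0^2+|\iota_\xi\omega|_0^2,\qquad
|\xi|\le1,\qquad |v|\le|v|_0 .
\end{equation}
Let $P$ be the space of complex forms on $X$ which are square integrable for
this pointwise norm and for \emph{Lebesgue} measure. Let $d$ be the closure
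of the exterior derivative on forms smooth up to the boundary. By Hodge
theory with absolute boundary conditions \cite{BrL}, the operator $d+d^*$ is
self-adjoint with compact resolvent, and its kernel consists of the constant
functions. (The choice of measure changes $d^*$ by a term of order zero.)

Chain maps and chain homotopies are always required to be bounded and to
preserve the domain of the differential. We write $A\simeq_CA'$ if $A$ and
$A'$ are chain homotopic by a homotopy of norm at most $C$. For
$s\in\Sigma^2$ let $F_s$ be the move $(\alpha_s,1)$, and put
$\pi(s):=F_{s^{-1}}^*$.

\begin{proposition}\label{prop:action}
The $\pi(s)$ are chain maps of norm at most $C$. They satisfy
$\pi(e)\simeq_C1$ and $\pi(s)\pi(s')\simeq_C\pi(ss')$ for $s,s'\in\Sigma$.
\end{proposition}

\begin{proof}
Let $F(x)=c+L_ax$ be a move with $a\le2$, so that $|c|_0\le C$. Its
derivative $L_a$ is a Euclidean contraction, and
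$L_a\xi(x)=\xi(Fx)-\xi(c)$ with $|\xi(c)|_0\le C$. By \eqref{eq:metric} we
get $|F^*\omega|(x)\le C|\omega|(Fx)$ in all degrees. Moreover
\[
|\det L_a|^{-1}=e^{a\dim V/T}\le C .
\]
Hence $\|F^*\|\le C$ on $P$.

The composition $F_sF_{s'}$ is the move $(\alpha_s+\alpha_{s'}(\cdot-1),2)$.
Join it to $F_{ss'}$ by first applying the chosen homotopy of loops and then
decreasing $a$ from $2$ to $1$. Join $F_e$ to the identity by decreasing $a$
to $0$. Each of these is a piecewise smooth family of moves
$F_\theta=c_\theta+L_{a_\theta}$ with $|\dot c_\theta|_0\le C$ and
$|\dot a_\theta|\le C$. We have
$\partial_\theta F_\theta=v_\theta\circ F_\theta$ for the vector field
\[
v_\theta=\dot a_\theta\,\xi+\dot c_\theta-\dot a_\theta\,\xi(c_\theta),
\]
which has length at most $C$ by \eqref{eq:metric}. The homotopy operator
$\int F_\theta^*\iota_{v_\theta}\,d\theta$ therefore has norm at most $C$.
The homotopy formula extends from smooth forms to the domain of $d$ by
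continuity.
\end{proof}

\section{An almost equivariant map with small derivative}\label{sec:map}

In this section $\ell^2G$ is real, with norm $|\cdot|$ and the left regular
action. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace norm and the
Hilbert--Schmidt norm of a linear map.

\begin{proposition}\label{prop:y}
Let $\epsilon>0$. For all large $T$ there are a finite set $Z\subset G$ and
a $C^1$-map $y=(y_z)\colon X\to[0,\infty)^Z\subset\ell^2G$ such that
\[
\tfrac34\le|y(x)|\le2,\qquad |y(F_sx)-s\,y(x)|\le\epsilon,\qquad
\|dy_x\|_1\le\epsilon
\]
for all $x\in X$ and $s\in\Sigma$.
\end{proposition}

We first construct a map $q$ with $\|dq\|_2\le C/\sqrt T$. Since $\dim X$ is
of order $T$, this only bounds the trace norm by a constant. A second step
gains a factor $\sqrt{\log T}$.

\subsection{A Hilbert--Schmidt estimate}

Let $x\in X$, and choose $w$ as in Lemma \ref{lem:X}. On $[0,4T]$ we have
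$|x-w|\le2\delta$ and $|x'|\le C$. Thus $x$ is a path in $K'$. Let
$\tilde x$ be its lift starting in the lifted $2\delta$-ball about the base
point. Then $\tilde x(t)$ stays in the lifted $2\delta$-ball about
$\tilde w(t)$. Applying this to the image of $x$ under a move gives, for
$t\in[1,4T]$ and $a\in[0,1]$:
\begin{equation}\label{eq:lifts}
\begin{gathered}
\widetilde{L_ax}(t)=\tilde x(t-a),\\
\widetilde{F_sx}(t)\text{ and }s\,\widetilde{L_1x}(t)
\text{ lie in one lifted ball, at distance }|\cE\alpha_s(t)|.
\end{gathered}
\end{equation}

Fix $\beta$ with $\sum_ze^{-\beta|z|/2}<\infty$. Choose a smooth compactly
supported function $\chi\ge0$ on $\tilde\Omega$ whose translates $\chi_g$
add up to $1$ near the preimage of $K'$. For $z\in G$ put
\[
r_z=\beta\sum_g|z^{-1}g|\,\chi_g .
\]
The elements $g$ whose $\chi_g$ have a given point in their support form a
set of bounded diameter, and $\sum_g d\chi_g=0$ over $K'$. Hence
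$|dr_z|\le C$ there, uniformly in $z$.

Choose a real $\psi\in C_c^\infty(1,2)$ with $\int\psi^2=1$, and put
$\psi_T(t)=T^{-1/2}\psi(t/T)$. For $t\in[0,3T]$ define
\begin{equation}\label{eq:gibbs}
\begin{gathered}
U_t(z)=\frac1T\int_t^{t+T}r_z(\tilde x(t'))\,dt',\qquad
f_t(z)=\frac{e^{-U_t(z)}}{\sum_{z'}e^{-U_t(z')}},\\
q_z(x)=\Bigl(\int\psi_T(t)^2f_t(z)\,dt\Bigr)^{1/2}.
\end{gathered}
\end{equation}
The sum converges because $|U_t(z)-\beta|z||\le CT$, and $q(x)=(q_z(x))_z$
is a unit vector.

\begin{lemma}\label{lem:q}
The map $q\colon X\to\ell^2G$ is $C^1$ and has the following properties.
\begin{enumerate}
\item $\|dq\|_2^2\le C/T$.
\item $|q(F_sx)-s\,q(x)|^2\le C/T$ for $s\in\Sigma$.
\item There is an equivariant family $(a_c)$ of non-negative unit vectors,
indexed by a countable $G$-set, such that
$\sum_c\langle v,a_c\rangle^2\le e^{CT}|v|^2$ for all $v\in\ell^2G$, and
such that for each $x\in X$ some $a_c$ satisfies $|q(x)-a_c|^2\le C/T$.
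\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Cauchy--Schwarz, the differential of $U_t(z)$ with respect to $x$ has
Euclidean norm at most $C/\sqrt T$. The same bound follows for $\log f_t(z)$
and then for $\log q_z$. Since $q_z\le e^{CT}e^{-\beta|z|/2}$ on $X$, the
map $q$ is $C^1$, and $\sum_z|dq_z|_0^2\le C/T$.

By \eqref{eq:lifts}, replacing $x$ by $L_ax$ amounts to replacing $\psi_T$
by $\psi_T(\cdot+a)$. The triangle inequality in $L^2(dt)$, applied for each
$z$, gives
\[
|q(L_ax)-q(x)|\le\|\psi_T(\cdot+a)-\psi_T\|_{L^2}\le Ca/T.
\]
So $|dq(\xi)|\le C/T$, and (1) follows.

(2) Suppose that $f'_t$ and $q'$ are obtained by \eqref{eq:gibbs} from
functions $U'_t$ with $|U'_t-U_t|\le C$. Then $\sqrt{f'_t}$ is the
normalization of the vector $e^{(U_t-U'_t)/2}\sqrt{f_t}$. Using the same
triangle inequality, we obtain
\begin{equation}\label{eq:compare}
|q'-q|^2\le\int\psi_T^2\,\bigl|\sqrt{f'_t}-\sqrt{f_t}\bigr|^2dt
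\le C\int\psi_T^2\sum_zf_t(z)\bigl(U'_t(z)-U_t(z)\bigr)^2dt .
\end{equation}
By \eqref{eq:lifts}, the value $U_t(sz)$ for $F_sx$ differs from the value
$U_t(z)$ for $L_1x$ by at most
$\frac CT\int_0^{4T}|\cE\alpha_s|\le C/\sqrt T$. Thus
$|q(F_sx)-s\,q(L_1x)|^2\le C/T$. Together with $|q(L_1x)-q(x)|\le C/T$ this
proves (2).

(3) The paths $\tilde x$ have bounded speed and lie over $K'$. So there is a
constant $C_1$ such that $|g^{-1}g'|\le C_1$ whenever
$\chi_g(\tilde x(t))\chi_{g'}(\tilde x(t'))\ne0$ and $|t-t'|\le2$. Our index
set consists of the sequences $c=(c_0,\dots,c_{4T-1})$ in $G$ with
$|c_j^{-1}c_{j+1}|\le C_1$. It is a free $G$-set with at most $e^{CT}$
orbits. Define $a_c$ by \eqref{eq:gibbs}, with
$\beta|z^{-1}c_{\lfloor t'\rfloor}|$ in place of $r_z(\tilde x(t'))$.

We have $a_c(z)\le e^{CT}e^{-\beta|z^{-1}c_0|/2}$, so the $\ell^1$-norm of
$a_c$ is at most $e^{CT}$. Young's inequality gives
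$\sum_g\langle v,ga_c\rangle^2\le e^{CT}|v|^2$. Summing over the orbits
proves the first assertion.

For the second, choose the $c_j$ independently at random, with $c_j=g$
having probability $\int_j^{j+1}\chi_g(\tilde x(t'))\,dt'$. The resulting
sequence belongs to the index set. For each $z$ the function
\[
t'\mapsto\beta|z^{-1}c_{\lfloor t'\rfloor}|-r_z(\tilde x(t'))
\]
is bounded by $\beta C_1$. Its integrals over the intervals $[j,j+1]$ are
independent and have mean zero. The interval $[t,t+T]$ consists of such
intervals and at most two shorter ones. Consequently the change in $U_t(z)$
is bounded by $\beta C_1$ and has mean square at most $C/T$. By
\eqref{eq:compare} the expectation of $|a_c-q(x)|^2$ is at most $C/T$.
\end{proof}

\subsection{From the Hilbert--Schmidt norm to the trace norm}

\begin{lemma}\label{lem:prox}
Let $L$ be sufficiently large. Let $(a_c)$ be an equivariant family of
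non-negative unit vectors in $\ell^2G$ with
$\sum_c\langle v,a_c\rangle^2\le2^L|v|^2$ for all $v$. There is an
equivariant $2$-Lipschitz $C^1$-map $\Phi\colon\ell^2G\to\ell^2G$ with
non-negative values such that
\[
|\Phi(q)-q|^2\le\frac{10}{\log L},\qquad
\|d\Phi_q\|_2^2\le8+\frac{320\,L}{\log L}
\]
for every unit vector $q$ which satisfies $|q-a_c|^2\le L^{-1/2}$ for some
$c$.
\end{lemma}

\begin{proof}
Put $\Theta(t)=\frac1L\max(0,1+t)^L$. For $\lambda\in[2,2\sqrt L]$ and
$q\in\ell^2G$ consider
\begin{equation}\label{eq:min}
\Psi(\lambda)=\min_{v\in\ell^2G}\Bigl[\sum_c\Theta(t_c)
+\frac\lambda2\bigl(|v-2q|^2-1\bigr)\Bigr],\qquad
t_c=\lambda(\langle v,a_c\rangle-1).
\end{equation}
Only indices with $\langle v,a_c\rangle>\frac12$ contribute. There are at
most $2^{L+2}|v|^2$ of them, and the sum is locally finite in $v$. The
bracket is $C^2$ and uniformly convex, so it has a unique minimizer $v$. It
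is characterized by
\[
\Phi_\lambda(q):=2q-v=\sum_cm_ca_c,\qquad m_c=\Theta'(t_c)\ge0 .
\]
The map $\Phi_\lambda$ is equivariant by uniqueness. By the implicit
function theorem it is $C^1$ in $(\lambda,q)$, with
\[
d\Phi_\lambda=2A(1+A)^{-1},\qquad
A=\lambda\sum_c\Theta''(t_c)\langle\cdot,a_c\rangle a_c\ge0 .
\]
In particular it is $2$-Lipschitz. We let $\Phi$ be the average of the
$\Phi_\lambda$ for the probability measure
$\frac2{\log L}\frac{d\lambda}\lambda$ on $[2,2\sqrt L]$.

Now let $q$ be as in the statement, and set
\[
E(\lambda)=|\Phi_\lambda(q)-q|^2+\sum_cm_c|a_c-q|^2 .
\]
We differentiate \eqref{eq:min} at the minimizer and substitute
$v=2q-\Phi_\lambda$:
\begin{align*}
\Psi'(\lambda)
&=\langle v,\Phi_\lambda\rangle-\sum_cm_c+\tfrac12|\Phi_\lambda|^2-\tfrac12\\
&=-\tfrac12|\Phi_\lambda-q|^2-\sum_cm_c\bigl(1-\langle q,a_c\rangle\bigr)
=-\tfrac12E(\lambda).
\end{align*}
Testing with $v=0$ gives $\Psi(2)\le3$. For a lower bound, keep only one
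index $c$ with $|q-a_c|^2\le L^{-1/2}$ and use $\Theta(t)\ge t$:
\[
\Psi(\lambda)\ge\lambda\min_v\bigl[\langle v,a_c\rangle
+\tfrac12|v-2q|^2-\tfrac32\bigr]=-\lambda|q-a_c|^2\ge-2 .
\]
Thus $\int_2^{2\sqrt L}E\,d\lambda\le10$. Equivalently,
\begin{equation}\label{eq:average}
\text{the average of }\lambda E(\lambda)\text{ is at most }20/\log L .
\end{equation}
Since $\lambda\ge2$, the first estimate follows by convexity.

For the second, note that $\langle v,\Phi_\lambda\rangle\ge0$ implies
$|v|\le2$. So at most $2^{L+4}$ indices contribute to $A$. Distinguishing
the cases $1+t\ge\frac14$ and $1+t<\frac14$ gives
$\Theta''\le4L\Theta'+L4^{2-L}$. The operator $(A(1+A)^{-1})^2$ is bounded
above both by $1$ and by $A$. We compute its trace in an orthonormal basis
containing $q$, using the first bound on $q$ and the second on $q^\perp$:
\[
\tfrac14\|d\Phi_\lambda\|_2^2\le1+\lambda\sum_c\Theta''(t_c)|a_c-q|^2
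\le1+4L\lambda E(\lambda)+\lambda L\,2^{10-L}.
\]
The last term is at most $1$ for large $L$. Now average and use
\eqref{eq:average}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:y}]
By Lemma \ref{lem:q}(3), for large $T$ Lemma \ref{lem:prox} applies at every
point of $q(X)$, with $L$ a constant multiple of $T$. Hence
\[
\|d(\Phi\circ q)\|_1\le\|d\Phi\|_2\,\|dq\|_2\le\frac C{\sqrt{\log T}} .
\]
The norm of $\Phi\circ q$ tends uniformly to $1$. Its defect of equivariance
is at most $C/\sqrt T$, since $\Phi$ is equivariant and $2$-Lipschitz. As
$\Phi(q(X))$ is compact, restricting to a sufficiently large finite set $Z$
of coordinates changes the map by an arbitrarily small amount. This
restriction does not increase the trace norm of the derivative.
\end{proof}

\section{Signature classes and the Baum--Connes map}\label{sec:assembly}

We now prove Theorem \ref{theo:assembly}. Write $h=\sum_sh_ss$, and let
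$\Sigma\ni e$ be a finite symmetric set containing the supports of $h$ and
$h^{-1}$. By naturality of $\mu_{max}$ we may assume that $\Sigma$ generates
$G$. Constants may now depend on $h$.

Represent $C^*G$ faithfully on a Hilbert space $\mathcal V$, and write $u_g$
for the image of $g$. Until Section \ref{subsec:cycle}, operators act on
tensor products with $\mathcal V$. Identity factors are omitted.

\subsection{The transferred form}

Let $Q=P\otimes P$, the space of $L^2$-forms on $X\times X$, with the
differential $d_Q=d\hot1-1\hot d^*$. The operator $D=d_Q+d_Q^*$ has compact
resolvent, and its kernel is spanned by $1\otimes1$. The graded flip $J$ is
a self-adjoint unitary with $Jd_QJ=-d_Q^*$. Put
\[
\pi_Q(s)=\pi(s)\otimes\pi(s^{-1})^*,\qquad\text{so that}\qquad
J\pi_Q(s)^*J=\pi_Q(s^{-1}).
\]
Adjoints of chain maps and homotopies for $d$ are chain maps and homotopies
for $d^*$. So Proposition \ref{prop:action} holds for $\pi_Q$ as well.

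Grade $\ell^2(\NN_0)$ by the parity of the index of the basis vectors $e_j$.
Let $c$ be the operator which exchanges $e_{2j}$ and $e_{2j+1}$ for all
$j\ge0$. Let $b$ annihilate $e_0$ and exchange $e_{2j+1}$ and $e_{2j+2}$.

Let $\cF$ be the graded tensor product of copies of $\ell^2(\NN_0)$ indexed
by $G$, formed with respect to the vector $e_0$. It has an orthonormal basis
$e_\nu$ indexed by the finitely supported functions $\nu\colon G\to\NN_0$.
We call the basis vector with $\nu=0$ the \emph{vacuum} and denote the
grading operator by $\gamma$. The copies $b_z,c_z$ of $b,c$ are odd and
self-adjoint, and they anticommute for different $z$. For a finitely
supported real vector $v$, the operator $c(v)=\sum_zv_zc_z$ has square
$|v|^2$. Permuting the factors with Koszul signs gives a unitary
representation $\varrho$ of $G$ which fixes the vacuum and satisfies
\[
\varrho(g)e_\nu=\pm e_{g\nu},\qquad
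\varrho(g)b_z\varrho(g)^{-1}=b_{gz},\qquad
\varrho(g)c_z\varrho(g)^{-1}=c_{gz}.
\]

On the ungraded tensor product $\mathcal V\otimes\CC^n\otimes Q\otimes\cF$
define
\[
\hat h=\sum_su_s\otimes h_s\otimes\pi_Q(s)\otimes\varrho(s),\qquad
S=J\hat h .
\]
Then $S$ is self-adjoint, commutes with $\gamma$, and has norm at most $C$.

\begin{lemma}\label{lem:gap}
There is $\kappa\in(0,1]$, independent of $T$, such that
$\|(D+tS)\zeta\|\ge\kappa|t|\,\|\zeta\|$ for $|t|\le1$ and all $\zeta$ in
the domain of $D$.
\end{lemma}

\begin{proof}
Form $\hat h'$ from $h^{-1}$ in the same way as $\hat h$ from $h$.
Proposition \ref{prop:action} gives homotopies of norm at most $C$ with
\[
1-\hat h'\hat h=d_Q\Xi_1+\Xi_1d_Q,\qquad
1-\hat h\hat h'=d_Q\Xi_2+\Xi_2d_Q .
\]
Consider the mapping cone differentials $\partial_t$ and the operator $\Xi$
given by
\[
\partial_t=\begin{pmatrix}d_Q&0\\t\hat h&-d_Q\end{pmatrix},\qquad
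\Xi=\begin{pmatrix}\Xi_1&\hat h'\\0&-\Xi_2\end{pmatrix}.
\]
The chain map $\partial_1\Xi+\Xi\partial_1$ is lower triangular with
identities on the diagonal, so its inverse has norm at most $C$. Hence
$\partial_1$ has a chain contraction of norm at most $C$. Conjugating by
$\mathrm{diag}(1,t)$ gives a contraction of $\partial_t$ of norm at most
$C/|t|$ for $t\ne0$. For $\omega$ in the domains of $\partial_t$ and
$\partial_t^*$ this yields
\[
|t|\,\|\omega\|\le C\bigl(\|\partial_t\omega\|+\|\partial_t^*\omega\|\bigr)
\le C\|(\partial_t+\partial_t^*)\omega\|,
\]
because the two ranges are orthogonal. Finally, conjugation by
$\mathrm{diag}(1,J)$ turns $\partial_t+\partial_t^*$ into
$\bigl(\begin{smallmatrix}D&tS\\tS&D\end{smallmatrix}\bigr)$. Apply this
operator to $(\zeta,\zeta)$.
\end{proof}

This lemma is the step which needs $h$ to be invertible over $\CC G$ rather
than over $C^*G$.

Given $\epsilon>0$, take $T$, $Z$ and $y$ from Proposition \ref{prop:y}. Let
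$Y$ be the operator on $Q\otimes\cF$ which at $(x,x')\in X\times X$
multiplies by $c(y(x)+y(x'))$. It is self-adjoint and anticommutes with
$\gamma$. Since $y$ is non-negative, $1\le Y^2\le16$.

\begin{lemma}\label{lem:commute}
The operator $Y$ preserves the domain of $D$, and $\|[D,Y]\|\le2\epsilon$,
$\|[S,Y]\|\le C\epsilon$.
\end{lemma}

\begin{proof}
Multiplication by a $C^1$-function preserves the domains of $d$ and $d^*$.
At a point of $X$ write $dy=\sum_j\sigma_j\,\theta_j\otimes v_j$, with
singular values $\sigma_j$, unit covectors $\theta_j$ and unit vectors
$v_j$. Then
\[
[d+d^*,c(y)]=\sum_j\sigma_j\,(\theta_j\wedge{}-\iota_{\theta_j})\otimes c(v_j)
\]
has norm at most $\sum_j\sigma_j\le\epsilon$. This gives the first estimate.

Next,
\[
[\pi(s)\otimes\varrho(s),c(y)]
=c(s\,y\circ F_{s^{-1}}-y)\,(\pi(s)\otimes\varrho(s))
\]
has norm at most $C\epsilon$. Taking adjoints gives the same bound for
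$[\pi(s^{-1})^*\otimes\varrho(s),c(y)]$. Hence
$\|[\pi_Q(s)\otimes\varrho(s),Y]\|\le C\epsilon$. Since $J$ commutes with
$Y$, the second estimate follows.
\end{proof}

\subsection{A loop of Fredholm operators}

For a small number $r>0$ put
\[
B=r\sum_{z\in G}(1+r^2|z|)\,b_z,\qquad\text{so that}\qquad
B^2e_\nu=r^2\sum_{z\in\supp\nu}(1+r^2|z|)^2\,e_\nu .
\]
For $s\in\Sigma$ we have
$B-\varrho(s)^{-1}B\varrho(s)=r^3\sum_z(|z|-|sz|)b_z$. The square of this
operator is at most $r^4B^2$. Therefore
\begin{equation}\label{eq:SB}
\|[S,B]\zeta\|\le Cr^2\|B\zeta\| .
\end{equation}
For $(t,\theta)$ in the rectangle $[-1,1]\times[0,1]$ define
\[
\cD_{t,\theta}=\gamma(D+tS)+B+\theta Y .
\]
These are bounded perturbations of the self-adjoint operator $\cD_{0,0}$,
whose square is $D^2+B^2$. It suffices to estimate them on the core spanned
by the tensor products of eigenvectors of $D$ with the vectors $e_\nu$. The
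operators $\cD_{t,0}$ preserve the vacuum summand and its complement.

\begin{lemma}\label{lem:sides}
For suitable $\epsilon$ and $r$, the operators $\cD_{t,\theta}$ are
uniformly bounded below on the sides $t=\pm1$ and $\theta=1$ of the
rectangle. On the side $\theta=0$ the same holds on the complement of the
vacuum summand.
\end{lemma}

\begin{proof}
Let $\zeta$ be a unit vector in the core, and put $B_\theta=B+\theta Y$. The
grading $\gamma$ commutes with $D+tS$ and anticommutes with $B_\theta$. So
the cross term in $\|\cD_{t,\theta}\zeta\|^2$ is
$\langle\gamma[D+tS,B_\theta]\zeta,\zeta\rangle$. Lemma \ref{lem:commute}
and \eqref{eq:SB} give
\begin{equation}\label{eq:square}
\|\cD_{t,\theta}\zeta\|^2\ge\|(D+tS)\zeta\|^2+\|B_\theta\zeta\|^2
-C\theta\epsilon-Cr^2\|B\zeta\| .
\end{equation}
Here $C$ and $\kappa$ do not depend on $\epsilon$, $T$ or $r$. Fix
$\epsilon$ with $C\epsilon\le\kappa^2/32$, and with it $T$ and $Z$. Since
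$\|B\zeta\|\le\|B_\theta\zeta\|+4$, Lemma \ref{lem:gap} gives, for small $r$,
\[
\|\cD_{t,\theta}\zeta\|^2\ge\kappa^2t^2+\tfrac12\|B_\theta\zeta\|^2
-\kappa^2/16 .
\]
This settles the sides $t=\pm1$.

Let $B_Z$ be the part of $B$ with $z\in Z$. For small $r$ we have
$\|B_Z\|\le\frac12$. The operator $B-B_Z$ anticommutes with $B_Z+Y$, so
$\|B_1\zeta\|\ge\|(B_Z+Y)\zeta\|\ge\frac12$. This settles the side
$\theta=1$.

If $\theta=0$ and $\zeta$ is orthogonal to the vacuum summand, then
$\|B\zeta\|\ge r$. The right hand side of \eqref{eq:square} is then at least
$r^2/2$, provided $Cr\le\frac12$.
\end{proof}

All parameters are now fixed. Let $\Pi$ be the spectral projection of
$\cD_{0,0}$ for $[-R,R]$, with $R$ large. Let
$\cH\subset\CC^n\otimes Q\otimes\cF$ be its range. Since $\Pi$ is a function
of $D^2+B^2$, we have
\[
\cH=\bigoplus_\nu\cH_\nu,\qquad\cH_\nu\subset\CC^n\otimes Q\otimes e_\nu .
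\]
Each $\cH_\nu$ is finite-dimensional. It vanishes unless $\nu$ is supported
in the finite set $Z'=\{z:|z|\le R/r^3\}$. Define
\[
\cA_{t,\theta}=\Pi\,\cD_{t,\theta}\,\Pi\in\CC G\otimes\mathcal B(\cH),
\]
and let $\cA^0_t\in\CC G\otimes\mathrm{End}(\cH_0)$ be the vacuum block of
$\cA_{t,0}$.

\begin{lemma}\label{lem:compress}
For large $R$, Lemma \ref{lem:sides} holds for $\cA_{t,\theta}$ as well, and
\[
[1_{(0,\infty)}(\cA^0_1)]-[1_{(0,\infty)}(\cA^0_{-1})]=\sgn(h)
\quad\text{in }K_0(C^*G).
\]
\end{lemma}

\begin{proof}
Let $N$ be bounded, and suppose that $\cD_{0,0}+N$ is bounded below by $a$.
For $\zeta=\Pi\zeta$ put $\zeta'=\cD_{0,0}^{-1}(1-\Pi)N\zeta$. This vector
is orthogonal to $\zeta$, and
\[
(\cD_{0,0}+N)(\zeta-\zeta')=\Pi(\cD_{0,0}+N)\zeta-N\zeta' .
\]
So the compression is bounded below by $a-\|N\|^2/R$. The argument also
applies on any summand which reduces both operators. This proves the first
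assertion.

On the vacuum summand, Lemma \ref{lem:gap} and the same argument show that
$\cA^0_t$ is bounded below by $\kappa|t|-Ct^2/R$. It is therefore invertible
for all $0<|t|\le1$, and we may replace $\pm1$ by $\pm t$ with $t>0$ small.
Each $\pi(s)$ fixes the constant function. Hence the compression of $S$ to
the kernel of $D$ in the vacuum summand is $h$. Let $D'$ be the invertible
part of $D$ on $\cH_0$. Taking the Schur complement shows that
$\cA^0_{\pm t}$ is congruent to
\[
(\pm th+O(t^2))\oplus(D'+O(t)).
\]
The contributions of $D'$ cancel in the difference, and $\sgn(h)$ remains.
\end{proof}

Identify the boundary of the rectangle with $S^1$, and let $\cA$ denote the
resulting loop. Choose an odd continuous function
$\varphi\colon\RR\to[-1,1]$ which equals the sign function outside a
sufficiently small neighbourhood of $0$. Then $\varphi(\cA)^2-1$ vanishes
except in the vacuum block over the side $\theta=0$. Thus $\varphi(\cA)$ is
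a loop of self-adjoint Fredholm operators on the Hilbert module
$C^*G\otimes\cH$. Its index in $K_1(C(S^1)\otimes C^*G)$ is represented by
the unitary $-\exp(i\pi\varphi(\cA))$, which differs from $1$ only in that
block. By Lemma \ref{lem:compress}, \emph{this index is, up to sign, the
Bott suspension of $\sgn(h)$}.

\subsection{The $K$-homology cycle}\label{subsec:cycle}

Let $\cR$ be the space of probability measures on $G$ which are supported in
some translate $gZ'$. It is a locally finite simplicial complex on which $G$
acts properly and cocompactly.

On $\ell^2G\otimes\cH$ let $G$ act by left translation in the first factor,
and let $u_s$ act by $\delta_g\mapsto\delta_{gs^{-1}}$. Then $\cA$ is a loop
of $G$-invariant operators. Let $f\in C_0(\cR)$ act on
$\delta_g\otimes\cH_\nu$ as multiplication by
\[
f(g\nu/|\nu|),\qquad |\nu|=\textstyle\sum_z\nu(z),
\]
where for $\nu=0$ we evaluate at the Dirac measure of $g$. This is a
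nondegenerate covariant representation.

\begin{lemma}\label{lem:pseudolocal}
For $f\in C_c(\cR)$ the commutator $[\cA_{t,\theta},f]$ is compact.
\end{lemma}

\begin{proof}
The operator $\cA_{t,\theta}$ is a finite sum of bounded terms. Each term
maps the summand indexed by $(g,\nu)$ into a single summand, with an
injective map on indices. The term coming from $D$ preserves $(g,\nu)$. The
terms coming from $S$ send it to $(gs^{-1},s\nu)$, which for $\nu\ne0$ lies
over the same point of $\cR$. The terms coming from $B$ and $Y$ change one
value of $\nu$ by $1$. For $|\nu|\ge2$ they move the point by at most
$2/|\nu|$ in the $\ell^1$-metric.

Only finitely many $g$ contribute to the commutator, and $f$ is uniformly
continuous. So the blocks of the commutator tend to zero as
$|\nu|\to\infty$. Finally, $\bigoplus_{|\nu|\le m}\cH_\nu$ is
finite-dimensional for each $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:assembly}]
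By Lemma \ref{lem:pseudolocal} and polynomial approximation, $\varphi(\cA)$
commutes with $C_0(\cR)$ modulo compact operators. The operator
$f(\varphi(\cA)^2-1)$ is compact because $\cH_0$ is finite-dimensional. So
$\varphi(\cA)$ defines a class
\[
x\in KK_1^G(C_0(\cR),C(S^1)).
\]

Recall how the maximal assembly map is computed \cite{MV}. One chooses a
real $\chi\in C_c(\cR)$ whose translates satisfy $\sum_g\chi_g^2=1$, and
replaces the operator $F$ of the cycle by the properly supported operator
$\mathrm{av}(F)=\sum_g\chi_gF\chi_g$. One then takes its index on the
completion of the compactly supported vectors. In our case these vectors
form $\CC G\otimes\cH$. The map $\delta_g\mapsto u_{g^{-1}}$ identifies the
completion with $C^*G\otimes\cH$, on which $u_s$ acts by left
multiplication.

The operator $\mathrm{av}(F)$ has Fourier coefficients in a fixed finite
subset of $G$, and these depend boundedly on those of $F$. Thus
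$\mathrm{av}$ is a bounded map from $C^*G\otimes_{\min}\mathcal B(\cH)$ to
itself. If $F$ is a polynomial in $\cA$, then
\[
\mathrm{av}(F)-F=\sum_g\chi_g[F,\chi_g]
\]
has finitely many Fourier coefficients, all compact by Lemma
\ref{lem:pseudolocal}. By continuity,
$\mathrm{av}(\varphi(\cA))-\varphi(\cA)$ is a loop of compact operators on
the module $C^*G\otimes\cH$.

Hence $\mu_{max}(x)$ is the index of $\varphi(\cA)$, which is the Bott
suspension of $\pm\sgn(h)$. The Kasparov product of $x$ with the fundamental
class of $S^1$ is an element of $K_0^G(\cR)$. Since assembly commutes with
this product, that element is mapped to $\pm\sgn(h)$.
\end{proof}

\section{Bordism and homotopy invariance}\label{sec:bordism}

Let $N>\dim M$ and $G=\Gamma\times\Gamma^N$. For $I\subset\{1,\dots,N\}$
define $j_I\colon\Gamma\to G$ by $j_I(g)=(g,g_1,\dots,g_N)$, where $g_i=g$
for $i\in I$ and $g_i=e$ otherwise.

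\begin{lemma}\label{lem:bordism}
$\sum_I(-1)^{|I|}\,[M,Bj_I\circ u]=0$ in $\Omega^{SO}_*(BG)$.
\end{lemma}

\begin{proof}
Give $B\Gamma$ a CW structure with one vertex, and take
$BG=B\Gamma\times B\Gamma^N$. Let $p_i$ collapse the $i$-th of the last $N$
factors to the vertex, and let $B_i$ be its image. The maps $p_i$ commute
and preserve every $B_j$. Put $B_{\le j}=B_1\cup\dots\cup B_j$.

We claim that $\prod_{i\le j}(1-p_{i*})$ vanishes on
$\Omega^{SO}_*(B_{\le j})$. By excision, $p_j$ acts as the identity on
$\Omega^{SO}_*(B_{\le j},B_{\le j-1})$. So the image of $1-p_{j*}$ comes
from $B_{\le j-1}$, and the claim follows by induction.

A cell of $BG$ of dimension less than $N$ lies in some $B_i$. By cellular
approximation, the class $[M,Bj_{\{1,\dots,N\}}\circ u]$ therefore comes
from $B_{\le N}$. It is annihilated by $\prod_{i\le N}(1-p_{i*})$, and
expanding this product gives the assertion.
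\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
(1) By Lemma \ref{lem:bordism} there is a manifold $W$ over $BG$ with
\[
\partial W=\coprod_I(-1)^{|I|}(M,Bj_I\circ u),
\]
and a corresponding manifold $W'$ for $M'$. Their boundaries are oriented
$G$-homotopy equivalent. Proposition \ref{prop:glue}, Theorem
\ref{theo:assembly} and Proposition \ref{prop:traces} give an element
$a'\in\cT(G)$ such that
\[
\eta_\sigma(\partial W')-\eta_\sigma(\partial W)=\sigma(a')
\qquad\text{whenever }\sigma(1)=0 .
\]

Let $\tau(1)=0$, and take the trace $\sigma=\tau\otimes\tau_e^{\otimes N}$.
Then $\sigma(j_I(g))=\tau(g)\tau_e(g)^{|I|}$. So
$\sigma\circ j_\emptyset=\tau$, while $\sigma\circ j_I=0$ for
$I\ne\emptyset$. By \eqref{eq:natural},
\[
\eta_\tau(M',u')-\eta_\tau(M,u)=\sigma(a')=\tau(a),
\]
where $a\in\CC\Gamma$ is the restriction of $a'$ to the subgroup
$\Gamma\times\{e\}$. A minimal projection in $\CC H$, with $H$ finite
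cyclic, has the form $|H|^{-1}\sum_g\omega(g)g$ for a character $\omega$.
Its restriction to $H\cap(\Gamma\times\{e\})$ is a rational multiple of a
projection. Hence $a\in\cT(\Gamma)$.

(2) Let $H\subset\Gamma$ be finite cyclic. The multisignatures of the
elements of $L_{2k}(\ZZ H)$ span the $(-1)^k$-eigenspace of complex
conjugation on $K_0(\CC H)\otimes\QQ$ \cite[Chapter 13A]{Wa}. So the cases
$k=3$ and $k=4$ together span the whole space. Let $M$ be a lens space of
dimension $2k-1$ with fundamental group $H$, mapped to $B\Gamma$ by the
inclusion. Wall's realization theorem \cite[Theorem 5.8]{Wa} realizes any
element of $L_{2k}(\ZZ H)$ by a smooth normal cobordism from $M$ to a
homotopy equivalent manifold $M'$. If the element has multisignature $x$,
then Theorem \ref{theo:aps} and linearity show that
$\eta_\tau(M')-\eta_\tau(M)=\pm2\tau(x)$ whenever $\tau(1)=0$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:iff} and \ref{cor:three}]
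The complex span of $\cT(\Gamma)$ is the span of the elements of finite
order. So for $\tau(1)=0$, Corollary \ref{cor:iff} follows from the two
parts of Theorem \ref{theo:main}. If $\tau(1)\ne0$, then $\eta_\tau(S^3)$ is
a non-zero multiple of the ordinary eta invariant, which depends on the
metric \cite{APS}.

Parts (1) and (4) of Corollary \ref{cor:three}, and the first assertion of
(3), are special cases of Corollary \ref{cor:iff}. The canonical trace and
the trivial character take rational values on $\cT(\Gamma)$, which gives
(2). The coefficient of an element of $\cT(\Gamma)$ at a group element of
order $d$ lies in $\QQ(e^{2\pi i/d})$, which completes (3).
\end{proof}

\appendix
\section{The signature formula: proof}\label{sec:app}

We follow the argument of \cite[Part I, Section 4]{APS}. Forms have
coefficients in the flat bundle with fibre $L^2(\mathcal N,\sigma)$, and
$\dim$ is the von Neumann dimension. Attach a cylinder
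$\partial W\times[0,\infty)$ with coordinate $r$ to obtain $\hat W$. Let
$\Delta$ be the Laplacian of $\partial W$, and put $b=\dim\ker\Delta$.

Let $\hat\cK$ be the space of solutions of $(d+d^*)\omega=0$ on $\hat W$
which on the cylinder have the form $\omega(r)=e^{-r\sqrt\Delta}\omega(0)$.
Let $\cK$ be the subspace on which the limit $\omega(\infty)$ vanishes. Both
spaces carry the norm of $L^2(W)$. Superscripts $\pm$ refer to the signature
grading. These spaces are the kernels and cokernels of the
Atiyah--Patodi--Singer problems. The von Neumann index theorem for a
positive finite trace, derived in \cite{AW} from the $C^*$-algebraic theorem
of \cite{PS}, gives for the two orientations of $W$
\begin{equation}\label{eq:apsindex}
\dim\cK^\pm-\dim\hat\cK^\mp
=\pm\Bigl(\sigma(1)\int_WL(W)-\tfrac12\eta_\sigma(\partial W)\Bigr)-\frac b2 .
\end{equation}

Each $\omega\in\hat\cK$ is closed and coclosed. Indeed, the integral of
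$|d\omega|^2=-\langle d\omega,d^*\omega\rangle$ over the part of $\hat W$ up
to $r$ is a boundary term. It is bounded by a multiple of
$\|\sqrt\Delta\,\omega(r)\|\,\|\omega(r)\|$, which tends to $0$.

By Stokes' theorem, the tangential parts of the limits $\omega(\infty)$
therefore form an isotropic subspace of $\ker\Delta$ for the nonsingular
intersection pairing. Its closure has dimension at most $b/2$. On
$\hat\cK^\pm$ the tangential part determines the limit, so
$\dim\hat\cK^\pm-\dim\cK^\pm\le b/2$. Adding the two equations
\eqref{eq:apsindex} shows that equality holds for both signs. Hence the
bracket in \eqref{eq:apsindex} equals $\dim\cK^+-\dim\cK^-$.

Since its elements are closed and coclosed, $\cK$ is graded by degree. Only
the middle degree contributes to the difference, and we now let $\cK^\pm$
denote the middle degree parts. By the $L^2$-de Rham theorem and its
compatibility with products \cite{LS}, \cite[Section 14]{PS}, we have
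$\sgn_\sigma(W)=\dim H^+-\dim H^-$. Here $H^\pm$ are the positive and
negative spectral subspaces of the wedge product form on the reduced de Rham
cohomology $H^k(W,\partial W)$. It remains to prove
$\dim H^\pm=\dim\cK^\pm$.

Extend the harmonic representative of a class in $H^\pm$ by zero to $\hat W$
and take its $L^2$-harmonic part. By the Kodaira decomposition on the
complete manifold $\hat W$, this preserves the wedge product form. Now take
the $\pm$-component and restrict to $W$. We obtain a bounded module map
$H^\pm\to\cK^\pm$. It is injective because the form is definite on $H^\pm$.
So $\dim H^\pm\le\dim\cK^\pm$.

Conversely, let $\cK^\pm_\epsilon\subset\cK^\pm$ be the closed submodule
defined by $1_{(0,\epsilon]}(\Delta)\omega(0)=0$. By normality of the trace,
its codimension tends to $0$ with $\epsilon$. On the cylinder and the
collar, such a form is $d\phi$, where
$\phi=-\int_r^\infty\iota_{\partial_r}\omega$ decays exponentially.
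Subtracting the differential of a cut-off of $\phi$ gives a closed form
supported in the interior of $W$, and does not change the wedge product
form. Projecting its class to $H^\pm$ gives a bounded module map
$\cK^\pm_\epsilon\to H^\pm$, again injective by definiteness. Letting
$\epsilon\to0$ gives $\dim\cK^\pm\le\dim H^\pm$. This proves Theorem
\ref{theo:aps}. \qed

{\small
\begin{thebibliography}{99}

\bibitem{APS} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer, Spectral
asymmetry and Riemannian geometry I, II, \emph{Math. Proc. Cambridge Philos.
Soc.} 77 (1975), 43--69; 78 (1975), 405--432.

\bibitem{AW} S. Azzali and C. Wahl, Two-cocycle twists and
Atiyah--Patodi--Singer index theory, \emph{Math. Proc. Cambridge Philos.
Soc.} 167 (2019); arXiv:1312.6373.

\bibitem{BL} A. Bartels and W. L\"uck, The Borel conjecture for hyperbolic
and CAT(0)-groups, \emph{Ann. of Math.} 175 (2012), 631--689.

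\bibitem{BR} M.-T. Benameur and I. Roy, The Higson--Roe exact sequence and
$\ell^2$ eta invariants, \emph{J. Funct. Anal.} 268 (2015), 974--1031.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es
des espaces localement sym\'etriques de courbure strictement n\'egative,
\emph{Geom. Funct. Anal.} 5 (1995), 731--799.

\bibitem{BrL} J. Br\"uning and M. Lesch, Hilbert complexes, \emph{J. Funct.
Anal.} 108 (1992), 88--132.

\bibitem{Ch} S. Chang, On conjectures of Mathai and Borel, \emph{Geom.
Dedicata} 106 (2004), 161--167.

\bibitem{CW} S. Chang and S. Weinberger, On invariants of Hirzebruch and
Cheeger--Gromov, \emph{Geom. Topol.} 7 (2003), 311--319.

\bibitem{FL} M. Farber and J. Levine, Jumps of the eta-invariant, with an
appendix by S. Weinberger, \emph{Math. Z.} 223 (1996), 197--246.

\bibitem{FJ} F.~T. Farrell and L.~E. Jones, $K$-theory and dynamics I,
\emph{Ann. of Math.} 124 (1986), 531--569.

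\bibitem{HK} N. Higson and G. Kasparov, $E$-theory and $KK$-theory for
groups which act properly and isometrically on Hilbert space, \emph{Invent.
Math.} 144 (2001), 23--74.

\bibitem{HR1} N. Higson and J. Roe, Mapping surgery to analysis I: analytic
signatures, \emph{$K$-Theory} 33 (2005), 277--299.

\bibitem{HR2} N. Higson and J. Roe, $K$-homology, assembly and rigidity
theorems for relative eta invariants, \emph{Pure Appl. Math. Q.} 6 (2010),
555--601.

\bibitem{Ke1} N. Keswani, Relative eta-invariants and $C^*$-algebra
$K$-theory, \emph{Topology} 39 (2000), 957--983.

\bibitem{Ke2} N. Keswani, Von Neumann eta-invariants and $C^*$-algebra
$K$-theory, \emph{J. London Math. Soc.} 62 (2000), 771--783.

\bibitem{KL} P. Kirk and M. Lesch, On the rho invariant for manifolds with
boundary, \emph{Algebr. Geom. Topol.} 3 (2003), 623--675.

\bibitem{LSB} T. Loring and H. Schulz-Baldes, Finite volume calculation of
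$K$-theory invariants, \emph{New York J. Math.} 23 (2017), 1111--1140.

\bibitem{Lu} W. L\"uck, The relation between the Baum--Connes conjecture and
the trace conjecture, \emph{Invent. Math.} 149 (2002), 123--152.

\bibitem{LR} W. L\"uck and H. Reich, The Baum--Connes and the Farrell--Jones
conjectures in $K$- and $L$-theory, in \emph{Handbook of $K$-theory},
Springer, 2005; arXiv:math/0402405.

\bibitem{LS} W. L\"uck and T. Schick, Various $L^2$-signatures and a
topological $L^2$-signature theorem, in \emph{High-dimensional manifold
topology}, World Scientific, 2003; arXiv:math/0209161.

\bibitem{Ma} V. Mathai, Spectral flow, eta invariants, and von Neumann
algebras, \emph{J. Funct. Anal.} 109 (1992), 442--456.

\bibitem{MV} G. Mislin and A. Valette, \emph{Proper group actions and the
Baum--Connes conjecture}, Birkh\"auser, 2003.

\bibitem{OA1} OpenAI, The $\ell^1$-Bass conjecture for discrete groups,
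preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{OA2} OpenAI, A torsion-free counterexample to the
Kadison--Kaplansky projection conjecture, preprint, September 2026,
\texttt{github.com/openai/math}.

\bibitem{PS} P. Piazza and T. Schick, Bordism, rho-invariants and the
Baum--Connes conjecture, \emph{J. Noncommut. Geom.} 1 (2007), 27--111;
arXiv:math/0407388.

\bibitem{Ra} A. Ranicki, The algebraic theory of surgery I, II, \emph{Proc.
London Math. Soc.} 40 (1980), 87--192 and 193--283.

\bibitem{Va} B. Vaillant, Index theory for coverings, arXiv:0806.4043.

\bibitem{Wa} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second
edition, Amer. Math. Soc., 1999.

\bibitem{We} S. Weinberger, Homotopy invariance of $\eta$-invariants,
\emph{Proc. Nat. Acad. Sci. U.S.A.} 85 (1988), 5362--5363.

\end{thebibliography}
}

\end{document}
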